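\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\divg}{\operatorname{div}_{\G}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]

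\title{Divergence of the Galerkin BEM for the combined field, magnetic field,
and double layer integral equations on polyhedral surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Galerkin boundary element method (BEM) with Raviart-Thomas or
Brezzi-Douglas-Marini elements is quasi-optimal for the electric field integral
equation on every Lipschitz polyhedral surface. We prove that this fails for the
combined field integral equation, the standard resonance-free formulation. For
every polynomial degree there are a sheared L-shaped prism and a shape-regular
family of triangulations on which, for every wave number and almost every
incident plane wave, the Galerkin solutions tend to infinity in $L^2$ as the
mesh is refined towards one vertex. Divergence also occurs for the magnetic
field equation with Rao-Wilton-Glisson elements, and for the classical double
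layer equation with piecewise polynomials of any degree. For lowest order
elements, all three methods are unstable even on suitable quasi-uniform meshes.
This answers in the negative the question whether the standard Galerkin BEM for
second-kind equations converges on all Lipschitz polyhedra.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec_intro}

This paper is concerned with boundary element approximations of the current
that a time-harmonic wave induces on a perfect conductor. The conductor is a
Lipschitz polyhedron $\Omega\subset\R^3$ with boundary $\G$. Three integral
equations for this current are in common use: the electric field equation
(EFIE), the magnetic field equation (MFIE), and the combined field equation
(CFIE) of Mautz and Harrington \cite{MH}. All three are usually discretised by
the Galerkin boundary element method (BEM), with Rao-Wilton-Glisson (RWG)
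elements \cite{RWG} or with their relatives of higher order, the Raviart-Thomas
(RT) and Brezzi-Douglas-Marini (BDM) elements.

For the EFIE this practice has a sound theory. Quasi-optimality on non-smooth
surfaces was proved for the $h$-version in \cite{HS,BC}, for the $hp$-version on
shape-regular meshes in \cite{BHH}, and for a class of anisotropic meshes in
\cite{BN}. Bespalov and Heuer \cite{BH} deduced the convergence rates in $h$ and
$p$ on quasi-uniform meshes from the singularity exponents. On closed surfaces
all these results exclude the interior resonances, which become ever denser as
the frequency grows. That is why the CFIE is preferred in computations, and one
would like to have the same theory for it. The obstacle is the magnetic field
operator, which is not compact when $\G$ has edges. The analyses known to us
therefore change either the equation, by inserting a regularising operator
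\cite{BuH}, or the test space (see \cite{LC}, where a stability condition is
assumed).

The same difficulty is much older in potential theory. The Galerkin method in
$L^2(\G)$ for the double layer equation converges on smooth surfaces and on
polygons \cite{Ch}. Elschner \cite{El} analysed spline Galerkin methods on
polyhedra under additional assumptions at the vertices. On general Lipschitz
surfaces the operator is coercive in a non-local inner product on
$H^{1/2}(\G)$ \cite{SW}, but this is not the inner product used in
computations; see \cite{We} for the history. The closest earlier work is that of
Chandler-Wilde and Spence \cite{CWS}. They found Lipschitz polyhedra on which
the operator is not a compact perturbation of a coercive one in $L^2(\G)$, and
concluded that the Galerkin method fails for \emph{some} asymptotically dense
sequence of subspaces. These subspaces come from an abstract argument. To our
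knowledge it has remained open whether the failure can occur for the piecewise
polynomial spaces of the BEM.

We show that it does occur, for the double layer equation as well as for the
MFIE and the CFIE. The polyhedron is an affine image of the L-shaped prism. On
shape-regular meshes refined geometrically towards one vertex, the Galerkin
solutions blow up for smooth data, and in the electromagnetic case for almost
every plane wave. For the CFIE and the double layer equation this holds for
every polynomial degree. For lowest order elements we also prove that
quasi-uniformity of the meshes does not restore stability. Thus the
quasi-optimality theorem on which \cite{BH} rests has no analogue for these
three equations.

At the critical vertex three faces lie almost on top of each other, like a
pleat. The integral operators then act almost pointwise between the faces. We
take this observation from \cite{CWS}, where it is applied to the pages of an
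``open book''. The new ingredient is a triangulation of the pleat for which the
Galerkin equations force the discrete solution, in the lowest order case, to
nearly double from each mesh layer to the next. As a result the Galerkin
operator on the infinitely refined mesh has negative Fredholm index. Testing
stability by such a limit operator is a classical idea (cf.\ \cite{PS}). The
index does not depend on the wave number or on the mesh away from the vertex.

Section~\ref{sec_problem} introduces the equations and the polyhedron. In
Section~\ref{sec_BEM} we describe the meshes and state the main results,
Theorems~\ref{thm_main} and~\ref{thm_qu}. The first is a consequence of a
general non-solvability result (Theorem~\ref{thm_gen}), which is derived in
Section~\ref{sec_gen} from technical lemmas. These lemmas are proved in
Section~\ref{sec_proofs}. Section~\ref{sec_qu} contains the proof of
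Theorem~\ref{thm_qu}.

The letter $C$ stands for positive constants that do not depend on the number
of a mesh layer or on the parameter being sent to its limit.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Formulation of the problem}\label{sec_problem}

Let $\G=\partial\Omega$ be a Lipschitz polyhedral surface homeomorphic to a
sphere, with outward unit normal $\bn$. We write $\ip{\cdot}{\cdot}$ for the
$L^2(\G)$ inner product and its extensions by duality, and $\|\cdot\|$ for the
$L^2(\G)$ norm of a function or a tangential field. For $\kappa\ge0$ let
$G_\kappa(x)=e^{i\kappa|x|}/(4\pi|x|)$, let $\Psi_\kappa$ be the single layer
operator with this kernel, and put
\[
 Ku(x)=\int_\G \partial_{\bn(y)}G_0(x-y)\,u(y)\,dy,\qquad
 M_\kappa u(x)=\int_\G \bn(x)\times\big(\nabla_xG_\kappa(x-y)\times u(y)\big)\,dy .
\]
Here $K$ acts on scalar functions and $M_\kappa$ on tangential fields. Both
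integrands vanish when $x$ and $y$ lie on the same face. The EFIE is posed in
$\bX=\bH^{-1/2}(\divg,\G)$ with the form
\[
 a(u,v)=\ip{\Psi_\kappa\divg u}{\divg v}-\kappa^2\ip{\Psi_\kappa u}{v}.
\]
We study the problems
\begin{equation}\label{bie}
 c(u,v)=\ip{f}{v}\qquad\text{for all }v,
\end{equation}
where $f$ is square integrable and $c$ is one of the forms
\begin{align}
 c(u,v)&=\ip{(\tfrac12-K)u}{v} &&\text{(double layer equation)},\label{DL}\\
 c(u,v)&=\ip{(\tfrac12-M_\kappa)u}{v}+\frac{i\eta}{\kappa}\,a(u,v)
   &&\text{(MFIE if $\eta=0$, CFIE if $\eta>0$)},\label{CFIE}
\end{align}
with $\kappa>0$. The natural norm is $\tn{u}=\|u\|$ for the double layer
equation and the MFIE, and $\tn{u}=\|u\|+\|\divg u\|_{H^{-1/2}(\G)}$ for the
CFIE.

A plane wave is given by an orthonormal pair $(d,d')$ in $\R^3$ through
$\bE^i=d'e^{i\kappa d\cdot x}$ and $\bH^i=d\times\bE^i$. ``Almost every plane
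wave'' refers to the rotation invariant measure on these pairs. The right-hand
side for (\ref{CFIE}) is then the tangential part of
$\bn\times\bH^i+\eta\bE^i$. The physical current has finite norm $\tn{\cdot}$
and solves (\ref{bie}). We call $\kappa$ \emph{resonant} if $\kappa^2$ is a
Maxwell eigenvalue of $\Omega$.

We will use the following classical facts, in which $K'$ is the adjoint of $K$.

\begin{prop}[\cite{Ve,MMP}]\label{prop_cont}
The operators $K$ and $M_\kappa$ are bounded in $L^2$. On $L^2(\G)$ the operator
$\frac12-K$ is invertible, and the kernel of $\frac12+K$ consists of the
constants. The operator $\Psi_0:H^{s-1}(\G)\to H^s(\G)$ is an isomorphism for
$0\le s\le1$, and it is coercive for $s=\frac12$. Moreover,
$\Psi_0K'=K\Psi_0$ and
\[
 M_0(\bn\times\nabla_\G\phi)=\bn\times\nabla_\G K\phi,\qquad
 \divg M_0u=-K'\divg u
\]
for $\phi\in H^1(\G)$ and square integrable tangential fields $u$.
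\end{prop}

Let us define the polyhedron. For $0<\omega,\theta\le\frac18$ consider the
independent linear forms
\[
 \ell_1=-\theta x_2-x_3,\qquad \ell_2=x_3-\theta x_2,\qquad
 \ell_3=\theta(2\omega x_1-x_2)-x_3 ,
\]
and set
\begin{equation}\label{prism}
 \Omega=\{x\in\R^3;\ |\ell_1|<1,\ |\ell_2|<1,\ 0<\ell_3<1,\
 \max\{\ell_1,\ell_2\}>0\}.
\end{equation}
This is a linear image of the standard L-shaped prism, and so it is a
star-shaped Lipschitz polyhedron with eight faces. The origin is an end point of
the re-entrant edge. The three faces meeting there are, near the origin,
\begin{align*}
 F_1&=\{x_3=-\theta x_2;\ x_1>0,\ x_2>0\},\\
 F_2&=\{x_3=\theta x_2;\ 0<x_2<\omega x_1\},\\
 F_3&=\{x_3=\theta(2\omega x_1-x_2);\ x_1<0\text{ or }x_2<\omega x_1\}.
\end{align*}
We use $(x_1,x_2)$ as coordinates on each of them. Over the sector
\[
 \Sigma=\{(x_1,x_2);\ 0<x_2<\omega x_1\}
\]
the faces $F_1,F_2,F_3$ lie one above the other, in this order from below. They
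cover the rest of the plane exactly once. As $\theta\to0$, the normal on $F_j$
tends to $(0,0,\nu_j)$, where $(\nu_1,\nu_2,\nu_3)=(1,-1,1)$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Galerkin BEM and the main results}\label{sec_BEM}

All meshes are conforming triangulations of $\G$, and $h$ is the largest
element diameter. A family of meshes is \emph{shape-regular} if its angles are
bounded below, and \emph{quasi-uniform} if, in addition, all element diameters
in a mesh are uniformly comparable to $h$.

Let $p\ge1$, and let $\CP_k$ denote the polynomials of total degree at most $k$
in two variables. For (\ref{DL}), the space $V(\Delta)$ on a mesh $\Delta$
consists of the discontinuous functions that lie in $\CP_{p-1}$ on each element.
For (\ref{CFIE}), it consists of the fields in $\bH(\divg,\G)$ that lie on each
element in $\CP_{p-1}^2+x\,\CP_{p-1}$ (RT) or in $\CP_p^2$ (BDM). The RWG
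elements are the RT elements with $p=1$. The Galerkin BEM seeks $u\in V(\Delta)$
with
\begin{equation}\label{BEM}
 c(u,v)=\ip{f}{v}\qquad\forall v\in V(\Delta).
\end{equation}
We recall two facts from the theory of the EFIE. The first is for comparison,
and the second is used in Section~\ref{sec_qu}.

\begin{prop}[\cite{HS,BHH}]\label{prop_EFIE}
Consider RT elements on a shape-regular family of meshes.

{\rm(i)} If $\kappa$ is not resonant and $h/p$ is small enough, the Galerkin
equations for the EFIE are uniquely solvable and quasi-optimal in $\bX$.

{\rm(ii)} There is a compact operator $\mathsf R$ from $\bX$ into $L^2$ with the
following property. For every $v\in V(\Delta)$ there is $v'\in V(\Delta)$ with
$\divg v'=\divg v$ and $\|v'-\mathsf Rv\|\le Ch^{1/2}\|v\|_{\bX}$.
\end{prop}

We now construct the meshes on the prism (\ref{prism}). Let $0<q<1$. For
$n\ge0$ define the nodes
\begin{gather*}
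 A_n=q^n(1,0)\in\bar F_1\cap\bar F_2,\qquad
 B_n=q^{n+1/2}(1,\omega)\in\bar F_2\cap\bar F_3,\\
 X_n=q^n(0,-1)\in F_3,\qquad Y_n=q^n(-1,0)\in F_3,\qquad
 Z_n=q^n(0,1)\in\bar F_3\cap\bar F_1 .
\end{gather*}
The pentagon $\Pi_n=A_nB_nX_nY_nZ_n$ is a closed curve on $\G$ around the
origin. The \emph{layer} $\CL_n$ between $\Pi_n$ and $\Pi_{n+1}$ consists of
five trapezoids. We cut them along the diagonals
\[
 A_nB_{n+1},\quad B_{n+1}X_n,\quad X_{n+1}Y_n,\quad Y_{n+1}Z_n,\quad Z_nA_{n+1}.
\]
For small $t>0$ we add two nodes, given by their coordinates $(x_1,x_2)$:
\begin{equation}\label{apex}
 B_n'=B_n+t(B_n-A_{n+1})\ \text{ on }F_1,\qquad
 A_{n+1}'=A_{n+1}\ \text{ on }F_3 .
\end{equation}
If $\omega$ is small, they lie inside the triangles $A_nA_{n+1}Z_n$ and
$B_nB_{n+1}X_n$, respectively. We split each of these two triangles into three
at its new node. Every layer now has 14 elements, and $\CL_n=q^n\CL_0$.

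Fix a triangulation of $\G$ whose elements at the origin are the five triangles
joining the origin to the sides of $\Pi_0$. Divide each of its elements into
$N^2$ congruent triangles, and call the result $\Delta_N$. The five elements of
$\Delta_N$ at the origin fill $N^{-1}\Pi_0$. We replace them by the layers
$N^{-1}\CL_n$, $0\le n<L$, and the five triangles filling $N^{-1}\Pi_L$. This
defines the mesh $\Delta_{N,L}$. Only finitely many shapes occur, so the family
$\{\Delta_{N,L}\}$ is shape-regular, and $h\le C/N$. Taking all layers gives an
infinite mesh $\Delta_{N,\infty}$ of $\G\setminus\{0\}$.

Here is our first main result.

\begin{theorem}\label{thm_main}
For every $p\ge1$ there are $q,t,\omega,\theta$ with the following property. On
the prism {\rm(\ref{prism})}, consider the double layer equation, or the CFIE
with RT or BDM elements and any $\kappa,\eta>0$, or, if $p=1$, the MFIE with RWG
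elements and any non-resonant $\kappa>0$. Then for every $N\ge1$ there is a
square integrable $v_N\ne0$ such that $\ip{f}{v_N}\ne0$ implies
\begin{equation}\label{blowup}
 \lim_{L\to\infty}\ \inf\big\{\|u\|;\ u\text{ solves {\rm(\ref{BEM})} on }
 \Delta_{N,L}\big\}=\infty ,
\end{equation}
where $\inf\emptyset=\infty$. For the CFIE and the MFIE, almost every plane wave
satisfies {\rm(\ref{blowup})} for all $N$. For the double layer equation, some
$f\in C^\infty(\R^3)$ does so.

In particular, for such data one can choose $L=L(N)$ so that, along the
shape-regular sequence $\Delta_{N,L(N)}$ with $h\to0$, the Galerkin solutions
either do not exist or have $L^2$ errors tending to infinity.
\end{theorem}

\begin{proof}
Take the parameters and $v_N$ from Theorem~\ref{thm_gen} below. Suppose that
(\ref{blowup}) fails. Then there are Galerkin solutions $u_L$, for a sequence
$L\to\infty$, with $\|u_L\|\le C$.

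For the CFIE, test (\ref{BEM}) with $u_L$. The second derivatives of
$G_\kappa-G_0$ are $O(|x|^{-1})$, so integration by parts gives
$|\ip{(\Psi_\kappa-\Psi_0)\divg u_L}{\divg u_L}|\le C\|u_L\|^2$. Hence
$\ip{\Psi_0\divg u_L}{\divg u_L}\le C$. Thus $\tn{u_L}\le C$ for all three
equations, and a subsequence converges weakly to some $u$. On each layer the
$u_L$ eventually lie in a fixed finite-dimensional space, so $u$ is a boundary
element function on $\Delta_{N,\infty}$. A boundary element function $v$ on that
mesh which vanishes near the origin belongs to $V(\Delta_{N,L})$ for large $L$.
Therefore $c(u,v)=\ip{f}{v}$ for all such $v$, and Theorem~\ref{thm_gen} gives
$\ip{f}{v_N}=0$.

For plane waves, $\ip{f}{v_N}$ is a real analytic function on the connected
manifold of pairs $(d,d')$. It is not identically zero by
Lemma~\ref{lm_waves}, so its zeros form a null set. We discard these sets for
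all $N$. For the double layer equation, Baire's theorem in $C^\infty(\R^3)$
provides $f$ with $\ip{f}{v_N}\ne0$ for all $N$. Finally, choose $L(N)$ so that
the infimum in (\ref{blowup}) exceeds $N$.
\end{proof}

The second main result shows that stability can be lost without unbounded local
refinement. It is proved in Section~\ref{sec_qu}.

\begin{theorem}\label{thm_qu}
There is a prism {\rm(\ref{prism})} with the following property. Consider the
double layer equation with piecewise constants, or the MFIE or the CFIE with RWG
elements. In each case there is a quasi-uniform sequence of meshes
$\Delta^{(j)}$ with $h\to0$, independent of $\kappa$ and (for the CFIE) of
$\eta$, such that
\begin{equation}\label{infsup}
 \lim_{j\to\infty}\ \inf_{0\ne u\in V(\Delta^{(j)})}\ \sup_{0\ne v\in V(\Delta^{(j)})}
 \frac{|c(u,v)|}{\tn{u}\,\tn{v}}=0 .
\end{equation}
\end{theorem}

\begin{remark}\label{rem_robust}
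Theorem~{\rm\ref{thm_main}} requires no fine tuning. One may take any $q<1$ with
$2q^{p+1}>1$, and then any sufficiently small $t$, $\omega$, $\theta$, in this
order. The proof of {\rm(\ref{blowup})} for $\ip{f}{v_N}\ne0$ uses the surface
and the mesh only near the origin.
\end{remark}

\begin{remark}\label{rem_scope}
The prism has small angles, and we give no explicit values for them. The blow-up
is proved in $L^2(\G)$, and we make no claim about weaker norms. We do not
decide whether the uniformly refined meshes $\Delta_N$ can be unstable, nor do
we treat the MFIE with elements of higher order.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{General non-solvability result}\label{sec_gen}

Let $V_\infty$ be the space of boundary element functions $u$ on
$\Delta_{N,\infty}$ with $\tn{u}<\infty$. Let $V_{\rm c}$ be the subspace of
those that vanish near the origin.

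\begin{theorem}\label{thm_gen}
Let $2q^{p+1}>1$, and let $t$, $\omega$, $\theta$ be sufficiently small, in this
order. For each of the methods in Theorem~{\rm\ref{thm_main}} and each $N$ there
is $v_N\in V_\infty\setminus\{0\}$ with the following property. If
$u\in V_\infty$ satisfies $c(u,v)=\ip{f}{v}$ for all $v\in V_{\rm c}$, then
$\ip{f}{v_N}=0$.
\end{theorem}

We call a bounded form on $U\times V$ \emph{Fredholm} if the induced operator
$U\to V'$ is Fredholm. If its index is negative, some $v\in V\setminus\{0\}$
annihilates the range. The index is unchanged by small perturbations, by compact
perturbations, and by adding the same finite number of dimensions to $U$ and to
$V$.

The essential part of $c$ is the \emph{static form} $b$, given by
$\ip{(\frac12-K)u}{v}$ for scalar functions and by $\ip{(\frac12-M_0)u}{v}$ for
fields. It is real, and we write it for real functions. We consider it in three
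cases:
\begin{itemize}
\item[(S)] scalar piecewise polynomials, for the double layer equation;
\item[(R)] RWG fields, for the MFIE;
\item[(D)] divergence-free RT or BDM fields, for the CFIE.
\end{itemize}
In each case let $\CV$ be the space of all such functions on
$\Delta_{1,\infty}$ that vanish outside $\Pi_0$.

It is convenient to represent them by differential forms $e=e_1dx_1+e_2dx_2$ on
the three faces. In case (S) we put $e=u\,dx_2$. Otherwise $e$ is the form
associated with the rotated field $u\times\bn$, so that its tangential traces
are continuous across the sides of the mesh and vanish on $\Pi_0$. In case (R),
$e$ is on each element a combination of $dx_1$, $dx_2$, and $x_1dx_2-x_2dx_1$.
In case (D), $e=d\Phi$, where $\Phi$ is continuous away from the origin,
piecewise in $\CP_{k+1}$, and zero on $\Pi_0$. Here $k=p$ for BDM elements and
$k=p-1$ otherwise. On a single element the coefficient $e_2$ ranges over
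\[
 \CP=\CP_k\ \text{ in cases (S) and (D)},\qquad
 \CP=\operatorname{span}\{1,x_1\}\ \text{ in case (R)}.
\]
In this representation $\CV$ does not depend on $\theta$. For real $\beta$, a
subscript $\beta$ on a space selects the elements with finite norm
\begin{equation}\label{weight}
 \|e\|_\beta^2=\sum_{n\ge0}q^{2\beta n}\|e\|_{L^2(\CL_n)}^2 .
\end{equation}

We will let first $\theta$ and then $\omega$ tend to zero. Writing $e^j$ for the
restriction of $e$ to $F_j$, the first limit is the form
\begin{equation}\label{flat}
 b^\flat(e,\tilde e)=\int_{\R^2\setminus\Sigma}e\cdot\tilde e
 +\int_\Sigma\Big[(e^1-e^2+e^3)\cdot\tilde e^1
 +(-e^1+e^2+e^3)\cdot(\tilde e^2+\tilde e^3)\Big].
\end{equation}
To describe the second limit, we call the four elements
\[
 A_nA_{n+1}B_n'\subset F_1,\qquad
 A_nB_nB_{n+1},\ A_nA_{n+1}B_{n+1}\subset F_2,\qquad
 B_nB_{n+1}A_{n+1}'\subset F_3
\]
of each layer \emph{thin}, and the other ten \emph{fat}. The fat elements have
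non-degenerate limits as $\omega\to0$. The thin elements do not depend on
$\omega$ in the stretched coordinates $(x_1,s)$, where $s=x_2/\omega$. Let $\CW$
be the space of scalar functions of $(x_1,s)$ that belong to $\CP$ on each thin
element and vanish elsewhere, with no continuity imposed. We define norms and a
form $b^*$ on $\CW$ by (\ref{weight}) and (\ref{flat}), using the measure
$dx_1\,ds$ and the sector $\{0<s<x_1\}$.

The following lemmas are proved in Section~\ref{sec_proofs}. The first three
hold in each of the cases (S), (R), and (D).

\begin{lemma}\label{lm_flat}
Fix $q,t,\omega$ and $0\le\beta<1$. The forms $b$ and $b^\flat$ are bounded on
$\CV_\beta\times\CV_{-\beta}$, and $2b\to b^\flat$ in norm as $\theta\to0$.
\end{lemma}

\begin{lemma}\label{lm_thin}
Fix $q$ and $t$, and let $\beta\ge0$ be small enough. If $b^*$ is Fredholm on
$\CW_\beta\times\CW_{-\beta}$, then for all small $\omega$ the form $b^\flat$ is
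Fredholm on $\CV_\beta\times\CV_{-\beta}$, with the same index.
\end{lemma}

\begin{lemma}\label{lm_index}
Let $2q^{p+1}>1$ and let $t>0$ be small enough. Then for all small $\beta>0$ the
form $b^*$ is Fredholm on $\CW_\beta\times\CW_{-\beta}$, with negative index.
\end{lemma}

\begin{lemma}\label{lm_waves}
Consider the CFIE, or the MFIE with non-resonant $\kappa$. If $\tn{v}<\infty$
and $\ip{\bn\times\bH^i+\eta\bE^i}{v}=0$ for all plane waves, then $v=0$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm_gen}]
By Lemmas~\ref{lm_flat}--\ref{lm_index} we can choose $t$, then
$\beta\in(0,\frac12)$, then $\omega$, and then $\theta$, so that $b$ has
negative index on $\CV_\beta\times\CV_{-\beta}$ in all three cases. By dilation
invariance the same holds on the layers of $\Delta_{N,\infty}$, which we again
denote by $\CL_n$. We extend the norm (\ref{weight}) to $\G$ by giving weight
one to the remaining elements. There are finitely many of these, so admitting
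them adds the same finite-dimensional space to the trial and test spaces. Hence
$b$ has negative index on the weighted spaces over all of $\G$.

We construct spaces $\CH_{-\beta}\subset V_\infty\subset\CH_\beta$ such that
$V_{\rm c}$ is dense in $\CH_{-\beta}$ and $c$ has negative index on
$\CH_\beta\times\CH_{-\beta}$. This proves the theorem. Indeed, there is then
$v_N\in\CH_{-\beta}\setminus\{0\}$ with $c(\cdot,v_N)=0$ on $\CH_\beta$, and by
density $\ip{f}{v_N}=c(u,v_N)=0$.

\medskip\noindent
{\bf Step 1: the double layer equation and the MFIE.}
Let $\CH_{\pm\beta}$ be the weighted spaces of cases (S) and (R), respectively.
Density of $V_{\rm c}$ follows by truncating the expansion in the local basis.
An operator with kernel $O(|x-y|^{-1})$ has norm at most $Cq^{\max\{m,n\}}$ from
$L^2(\CL_m)$ to $L^2(\CL_n)$. Since
$\sum_{m,n}q^{\max\{m,n\}-\beta|m-n|}<\infty$, it defines a compact form on the
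weighted spaces. This applies to $M_\kappa-M_0$ and to $\Psi_\kappa$. So $c$ has
the same index as $b$.

\medskip\noindent
{\bf Step 2: a right inverse of the divergence.}
Let $\CQ$ be the space of functions $\rho$ that are piecewise in $\CP_{p-1}$,
have zero mean, and satisfy $\|\rho\|_{1/2}<\infty$. On this space
\begin{equation}\label{equiv}
 \|\rho\|_{H^{-1/2}(\G)}\simeq\|\rho\|_{1/2}.
\end{equation}
The upper bound is dual to Hardy's inequality
$\||x|^{-1/2}\psi\|\le C\|\psi\|_{H^{1/2}(\G)}$. For the lower bound, test
$\rho$ with finite sums $\psi=\sum_Th_T\chi_T\rho$, where $h_T$ is the diameter
and $\chi_T$ the cubic bubble of the element $T$. Interpolation between $L^2$
and $H^1$ gives $\|\psi\|_{H^{1/2}(\G)}^2\le C\sum_Th_T\|\rho\|_{L^2(T)}^2$, and
the bound follows. No non-zero element of $H^{-1/2}(\G)$ is supported at a
point, so this argument also shows that $\divg V_\infty\subset\CQ$.

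For $\rho\in\CQ$ let $\mu_n$ be its integral over the region inside $\Pi_n$.
Then $|\mu_n|\le Cq^{n/2}\|\rho\|_{1/2}$. On $\Pi_n$ prescribe a normal
component that is constant on one side, is zero on the other four, and has
outward flux $\mu_n$. With these boundary values, solve $\divg R\rho=\rho$ in
the boundary element space on each layer and on the rest of $\G$, using a fixed
linear solution operator and dilation. We obtain
\[
 \|R\rho\|_{L^2(\CL_n)}\le
 C\big(q^n\|\rho\|_{L^2(\CL_n)}+|\mu_n|+|\mu_{n+1}|\big)
 \le Cq^{n/2}\|\rho\|_{1/2}.
\]
Since $\beta<\frac12$, the operator $R$ is compact with respect to the norms
$\|\cdot\|_{\pm\beta}$. If $\rho$ vanishes near the origin, so does $R\rho$.

\medskip\noindent
{\bf Step 3: the CFIE.}
Let $\CD_{\pm\beta}$ be the weighted spaces of case (D) on $\G$, and put
$\CH_{\pm\beta}=\CD_{\pm\beta}\oplus R\CQ$, with norm
$\|z\|_{\pm\beta}+\|\rho\|_{1/2}$ for $z+R\rho$. Functions vanishing near the
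origin are dense in $\CQ$, by truncation and correction of the mean. They are
dense in $\CD_{-\beta}$ as well: replace the nodal values of the potential
$\Phi$ on and inside $\Pi_n$ by $\Phi(A_n)$, and let $n\to\infty$. Hence
$V_{\rm c}$ is dense in $\CH_{-\beta}$, and (\ref{equiv}) gives
$\CH_{-\beta}\subset V_\infty\subset\CH_\beta$. By Steps~1 and~2, and since
$\Psi_\kappa-\Psi_0:H^{-1/2}(\G)\to H^{1/2}(\G)$ is compact,
\[
 c(z+R\rho,\tilde z+R\tilde\rho)=b(z,\tilde z)
 +\frac{i\eta}{\kappa}\ip{\Psi_0\rho}{\tilde\rho}+\text{a compact form}.
\]
The second term is invertible on $\CQ\times\CQ$ by coercivity and
(\ref{equiv}). So $c$ has the same index as $b$ in case (D).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs of technical lemmas}\label{sec_proofs}

\subsection{Proof of Lemma~\ref{lm_flat}}

We prove the assertion for all piecewise polynomials of degree at most $p$,
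without continuity conditions. Split the forms into blocks that couple $\CL_m$
with $\CL_n$. By dilation invariance, the blocks depend only on $m-n$ once the
functions are normalised in $L^2$. The kernels are bounded by $C|x-y|^{-2}$.
Hence for large $|m-n|$ the blocks of $b$ have norm at most $Cq^{|m-n|}$,
uniformly in $\theta$, while those of $b^\flat$ vanish. Since
$\sum_jq^{(1-\beta)|j|}<\infty$, it suffices to prove convergence for each pair
of elements.

Elements on the same face contribute only the $L^2$ inner product, which
converges to the one in the coordinate plane. Let $T\subset F_j$ and
$T'\subset F_m$ with $j\ne m$, and let $u$ be a polynomial on $T'$, extended by
zero. For $x\in T$,
\[
 2Ku(x)=\frac1{2\pi}\int_{T'}\frac{\bn(y)\cdot(x-y)}{|x-y|^3}\,u(y)\,dy
\]
is, up to sign, the Poisson integral of $u$ over the plane of $F_m$. It is
bounded by $\sup|u|$. As $\theta\to0$, it converges almost everywhere to
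$\nu_m\sgn(j-m)\,u(x_1,x_2)$. By dominated convergence, the limit of $I-2K$ acts
over $\Sigma$ by the matrix
\begin{equation}\label{matrix}
 \big(\delta_{jm}-\nu_m\sgn(j-m)\big)_{j,m=1}^3=
 \begin{pmatrix}1&-1&1\\-1&1&1\\-1&1&1\end{pmatrix},
\end{equation}
and elsewhere as the identity. This is (\ref{flat}).

For tangential polynomial fields $u$ on $T'$ and $v$ on $T$ we have
\[
 \ip{M_0u}{v}=\int_T\int_{T'}\Big[(v(x)\cdot\nabla_xG_0)\,(\bn(x)\cdot u(y))
 +\frac{\bn(x)\cdot(x-y)}{4\pi|x-y|^3}\,u(y)\cdot v(x)\Big]dy\,dx .
\]
In the first term $|\bn(x)\cdot u(y)|\le C\theta$. Also,
$\int_{T'}|x-y|^{-2}dy\le C(1+|\log\delta(x)|)$, where $\delta(x)$ is the
distance from $x$ to the plane of $F_m$. This distance is comparable to
$\theta|\ell(x_1,x_2)|$ for a fixed linear form $\ell\ne0$. So the first term is
$O(\theta|\log\theta|)$. The second term contains the Poisson kernel for the
plane of $F_j$, and it tends to $\frac12\nu_j\sgn(j-m)\int u\cdot v$. In the
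limit $u\cdot v=\nu_m\nu_j\,e^m\cdot\tilde e^j$, where $e$ and $\tilde e$
represent $u$ and $v$. We arrive at (\ref{matrix}) again. \qed

\subsection{Proof of Lemma~\ref{lm_thin}}

{\bf Step 1: extension from the thin elements.}
We construct a linear map $\Lambda_0:\CW\to\CV$ such that $\Lambda_0u$ has the
coefficient $u$ in front of $ds$ on the thin elements. In case (S) we take
$\Lambda_0u=u\,ds$.

In the other two cases we use two properties of the mesh. First, the thin
elements, linked through their common sides, form a tree. Those on $F_2$ form a
chain that starts at $A_0B_0$, and the others are leaves attached to the chain.
So each thin element has an \emph{entry side}, through which it is reached from
$A_0B_0$. Second, $x_1$ is non-constant on every side of a thin element. Hence
any admissible tangential trace on such a side is the trace of a unique form
$g(x_1)\,dx_1$, where $g$ is a constant in case (R) and a polynomial of degree
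at most $k$ in case (D). These forms belong to the local spaces.

Let $u$ be supported on a single thin element $T\subset\CL_n$. On $T$ choose a
form of the local space whose $ds$-coefficient is $u$, and add a term
$g(x_1)\,dx_1$ so that its trace on the entry side vanishes. On the whole branch
of the tree beyond any other side of $T$, continue it by the form $g(x_1)\,dx_1$
with the matching trace. On the remaining thin elements take zero. This form is
tangentially continuous. To extend it to the fat elements in case (R), set the
remaining edge degrees of freedom to zero. In case (D) it equals $d\Phi$ on the
thin elements, with $\Phi(A_0)=0$. We give $\Phi$ the value $\Phi(A_m)$ at the
remaining Lagrange nodes of $\bar\CL_m\setminus\Pi_{m+1}$.

Measure the result in the coordinates $(x_1,s)$ on thin elements and $(x_1,x_2)$
on fat elements. It vanishes on $\CL_m$ for $m<n$. For $m\ge n$ its $L^2$ norm
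on $\CL_m$ is at most $Cq^{m-n}\|u\|_{L^2(T)}$, uniformly in $\omega$. Indeed, by
dilation we may take $n=0$, and then $g$ is bounded by $C\|u\|_{L^2(T)}$ and
$\CL_m$ has diameter $O(q^m)$. Summing over $T$ defines $\Lambda_0$, and Young's
inequality shows that it is bounded for the weights $\pm\beta$.

Put $\Lambda=\omega^{1/2}\Lambda_0$ and return to the coordinates $(x_1,x_2)$.
Then
\begin{equation}\label{lift}
 \Lambda u=\omega^{-1/2}u\,dx_2+r,\qquad
 \|r\|_{\pm\beta}\le C\omega^{1/2}\|u\|_{\pm\beta},
\end{equation}
and the first term has the same norm as $u$.

\medskip\noindent
{\bf Step 2: the complement.}
Let $\CN\subset\CV$ consist of the forms that vanish on all thin elements.
Suppose that $e\in\CV$ has $e_2=0$ on all thin elements. In cases (R) and (D) it
then equals some $g(x_1)\,dx_1$ on each of them. Its trace on $A_0B_0$ is zero,
so by following the tree we find $e\in\CN$. In case (S) this is immediate. Hence
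$\CV_{\pm\beta}=\CN_{\pm\beta}\oplus\Lambda\CW_{\pm\beta}$.

The space $\CN$ has a local basis, normalised in $L^2$, for which the norm on
each layer is equivalent to the Euclidean norm of the coefficients, uniformly in
$\omega$. In case (D) we use here that $\Phi$ vanishes on the thin elements of
each layer. The Gram matrix of this basis is block tridiagonal, and it is
uniformly bounded and positive definite on $\ell^2$. Conjugation with the
weights $q^{\beta n}$ changes it by $O(\beta)$. So for small $\beta$ the $L^2$
inner product is an invertible form on $\CN_\beta\times\CN_{-\beta}$, uniformly
in $\omega$.

\medskip\noindent
{\bf Step 3: decoupling.}
Only a fraction $O(\omega)$ of the area of a fat element lies over $\Sigma$.
Hence the restriction of $e\in\CN$ to $\Sigma$ has norm at most
$C\omega^{1/2}\|e\|_{\pm\beta}$. Together with (\ref{lift}), this gives
\begin{equation}\label{decouple}
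 b^\flat(e+\Lambda u,\tilde e+\Lambda v)=(e,\tilde e)_{L^2}+b^*(u,v)
 +O(\omega^{1/2})\,(\|e\|_\beta+\|u\|_\beta)(\|\tilde e\|_{-\beta}+\|v\|_{-\beta})
\end{equation}
for $e,\tilde e\in\CN$. The first term is uniformly invertible, and the second
does not depend on $\omega$. The lemma follows from the stability of the index.
\qed

\subsection{Proof of Lemma~\ref{lm_index}}\label{sec_proof_index}

We work in the plane $(x_1,s)$ and write $(\cdot,\cdot)_S$ and $\|\cdot\|_S$ for
the inner product and the norm of $L^2(S)$.

\medskip\noindent
{\bf Step 1: geometry.}
The trapezoid $E_n=A_nB_nB_{n+1}A_{n+1}$ is the union of the triangles
\[
 T_n^1=A_nA_{n+1}B_n\qquad\text{and}\qquad T_n^3=B_nB_{n+1}A_{n+1}.
\]
The mesh on $F_2$ cuts $E_n$ along the \emph{other} diagonal. The thin element
on $F_3$ is $T_n^3$. By (\ref{apex}), the thin element on $F_1$ is the union of
$T_n^1$ and the narrow triangle $A_nB_nB_n'$. Let $S_n$ be the part of this
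narrow triangle inside the sector $\{0<s<x_1\}$, and let $R_n$ be the rest. For
small $t$,
\begin{equation}\label{areas}
 S_n\subset T_{n-1}^3,\qquad |S_n|\simeq t\,q^{2n},\qquad |R_n|\le Ct^2q^{2n}.
\end{equation}

\medskip\noindent
{\bf Step 2: change of variables.}
For $u\in\CW$ let $P_n\in\CP$ be the value of $u^1$ on the $n$th thin element of
$F_1$. Write
\[
 u^2=P_n+w^2\ \text{ on }E_n,\qquad u^3=-P_n+w^3\ \text{ on }T_n^3,\qquad
 \sigma=w^2+w^3,
\]
where $w^3=0$ on $T_n^1$. The function $\sigma|_{E_n}$ ranges over a
finite-dimensional space $U_n$ that does not depend on $t$. It determines $w^2$
and $w^3$. Indeed, if $\sigma=0$ then $w^2=0$ on $T_n^1$, which meets both
elements of $F_2$ in open sets. Consequently
\begin{equation}\label{sup}
 \sup_{E_n}\,(|w^2|+|w^3|)\le Cq^{-n}\|\sigma\|_{E_n},
\end{equation}
and $u\mapsto((P_n),\sigma)$ is an isomorphism of the weighted spaces. Let
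$(Q_n)$ and $\tilde\sigma$ be the corresponding variables for the test function
$v$.

On $T_n^1$ the integrand over the sector in (\ref{flat}) is
$-\sigma Q_n+\sigma(Q_n+\tilde\sigma)=\sigma\tilde\sigma$. On
$T_{n-1}^3\setminus S_n$ it is again $\sigma\tilde\sigma$. On $S_n$ it is
\[
 (P_n-2P_{n-1}+w^3-w^2)\,Q_n+(\sigma-P_n)\,\tilde\sigma .
\]
Therefore
\begin{equation}\label{bstar}
 b^*(u,v)=\sum_{n\ge0}\Big[(\sigma,\tilde\sigma)_{E_n}-(P_n,\tilde\sigma)_{S_n}
 +(P_n-2P_{n-1}+w^3-w^2,Q_n)_{S_n}+(P_n,Q_n)_{R_n}\Big].
\end{equation}
Here $P_{-1}=0$, and $w^2,w^3,\tilde\sigma$ vanish on $S_0$.

\medskip\noindent
{\bf Step 3: elimination of $\sigma$.}
The block of (\ref{bstar}) that couples $\sigma$ with $\tilde\sigma$ is the
identity. So it is enough to find the index of the Schur complement. This is
obtained by taking for $\sigma|_{E_{n-1}}$ the orthogonal projection of
$P_n1_{S_n}$ onto $U_{n-1}$. Using (\ref{areas}) and (\ref{sup}) twice, we get
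\[
 \|\sigma\|_{E_{n-1}}\le Ct^{1/2}\|P_n\|_{S_n},\qquad
 \|w^3-w^2\|_{S_n}\le Ct\,\|P_n\|_{S_n}.
\]
On the triangle $S_n\cup R_n$ the maximum of $P^2$, $P\in\CP$, is bounded by a
constant times its mean, and by affine invariance the constant depends only on
$p$. So (\ref{areas}) also gives $\|P\|_{R_n}^2\le Ct\|P\|_{S_n}^2$. The Schur
complement is thus
\begin{equation}\label{schur}
 \sum_{n\ge0}\big((I+\Theta_n)P_n-2P_{n-1},\,Q_n\big)_{S_n},
\end{equation}
where $\Theta_n:\CP\to\CP$ has norm at most $Ct$ with respect to
$\|\cdot\|_{S_n}$. This is the doubling recursion mentioned in the introduction.

\medskip\noindent
{\bf Step 4: the index.}
Define $D:\CP\to\CP$ by $(DP)(\xi)=qP(q\xi)$, and set $\hat P_n=D^nP_n$. Then
$\|\hat P_n\|_{S_0}=\|P_n\|_{S_n}$. By self-similarity,
$\Theta=D^n\Theta_nD^{-n}$ is the same for all $n\ge1$. Up to an invertible
factor and a change of finite rank, (\ref{schur}) is the operator
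\[
 (\hat P_n)\mapsto(\hat P_n-\mathsf T\hat P_{n-1}),\qquad
 \mathsf T=2(I+\Theta)^{-1}D,
\]
on sequences with $\sum_nq^{2\beta n}\|\hat P_n\|_{S_0}^2<\infty$.

The eigenvalues of $2D$ have the form $2q^{1+j}$ with $0\le j\le p$, so they all
exceed one. Moreover $\det(I+\Theta)=1+O(t)$. Hence $|\det\mathsf T|>1$ for
small $t$, and we fix such a $t$. For all small $\beta>0$, the matrix
$q^\beta\mathsf T$ has no eigenvalue on the unit circle and at least one outside
it.

Let $\mathsf S$ be the forward shift on $\ell^2(\mathbb N_0)$. The operator
$I-\lambda\mathsf S$ has index $0$ if $|\lambda|<1$ and index $-1$ if
$|\lambda|>1$. Putting $\mathsf T$ in triangular form, we see that the index of
$b^*$ is minus the number of eigenvalues of $q^\beta\mathsf T$ outside the unit
circle. It is negative. \qed

\subsection{Proof of Lemma~\ref{lm_waves}}

Put $w=\bar v$ and $m=w\times\bn$, and let $\mathcal S$ be the single layer
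potential with kernel $G_\kappa$. The fields
\begin{align*}
 \bE&=\curl\mathcal Sm+i\kappa\eta\,(1+\kappa^{-2}\nabla\operatorname{div})\mathcal Sw,\\
 \bH&=-i\kappa\,(1+\kappa^{-2}\nabla\operatorname{div})\mathcal Sm+\eta\curl\mathcal Sw
\end{align*}
form a radiating solution of Maxwell's equations off $\G$. The far field of
$\bE$ satisfies
\[
 4\pi\,d'\cdot\bE^\infty(-d)=i\kappa\int_\G(\bH^i\cdot m+\eta\,\bE^i\cdot w)
 =i\kappa\,\ip{\bn\times\bH^i+\eta\bE^i}{v}=0 .
\]
By Rellich's lemma, $\bE=\bH=0$ outside $\Omega$. The formula for $\bH$ then
shows that $\operatorname{div}\mathcal Sm=\mathcal S\divg m$ is of class $H^1$
up to $\G$ from the outside. Its trace $\Psi_\kappa\divg m$ therefore lies in
$H^{1/2}(\G)$, and so does $\Psi_0\divg m$. By Proposition~\ref{prop_cont},
$\divg m\in H^{-1/2}(\G)$. Hence $\bE,\bH\in\bH(\curl,\Omega)$.

The jump relations give the interior traces $\bn\times\bE=\bn\times w$ and
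$\bn\times\bH=-\eta w$. By Green's formula,
\[
 0=\operatorname{Re}\int_\G(\bE\times\bar\bH)\cdot\bn=\eta\|w\|^2 .
\]
This settles the case $\eta>0$. If $\eta=0$, then $\bn\times\bH=0$. Since
$\kappa$ is not resonant, $\bH=\bE=0$ in $\Omega$, and again $w=0$. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of the result for quasi-uniform meshes}\label{sec_qu}

In this section we prove Theorem~\ref{thm_qu}. We consider cases (S), (R), and
(D) with lowest order elements. Thus $\CP$ consists of the constants, except in
case (R), where it has dimension two. The sign of the determinant of a real
bilinear form does not depend on the basis. We will change this sign by moving
two nodes.

\medskip\noindent
{\bf Step 1: a local mesh whose determinant changes sign.}
Fix $q$. Triangulate the inside of $\Pi_0$ by the layer $\CL_0$ and the five
triangles that fill $\Pi_1$, but replace (\ref{apex}) by
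\[
 B_0'=B_0+t_1(B_0-A_0),\qquad A_1'=A_1+t_3(A_1-B_1),
\]
with small $t=(t_1,t_3)\in\R^2$. There are five thin elements, the new one being
$0A_1B_1$. We identify $\CW$ with $\CP^5$.

For $t=0$, the computation in Section~\ref{sec_proof_index} gives
$b^*(u,v)=(\sigma,\tilde\sigma)_{E_0}+(u^2,v^2)_{0A_1B_1}$. This form is
symmetric and positive semi-definite. Its kernel consists of the functions
$u_P$, $P\in\CP$, with $u^1=P$, $u^2=P1_{E_0}$, and $u^3=-P$ on the respective
thin elements.

For $t\ne0$ the form changes by $O(|t|)$. Within $E_0$, the integrand of
$b^*(u_P,u_Q)$ is $PQ$, $0$, or $-PQ$ at the points covered by none, one, or
both of the thin elements on $F_1$ and $F_3$. Outside $E_0$ it is supported on
an area $O(|t|^2)$. Parametrise the diagonal from $A_1$ to $B_0$ by
$\lambda\in[0,1]$. Then
\[
 b^*(u_P,u_Q)=-2\int_0^1\big(t_1|T_0^1|\,\lambda+t_3|T_0^3|\,(1-\lambda)\big)
 PQ\,d\lambda+O(|t|^2).
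\]
The Schur complement of $b^*$ on the functions $u_P$ has the same expansion.

Let $\delta>0$ be small. For $(t_1|T_0^1|,t_3|T_0^3|)=(-\delta,-\delta)$ the
leading term is positive definite. If $\dim\CP=1$, it is negative for
$(\delta,\delta)$. If $\dim\CP=2$, take $(\delta,-\delta)$. In the basis
$\{1,2\lambda-1\}$ the leading term is then symmetric with zero diagonal and
non-zero off-diagonal entries, so its determinant is negative.

In each case we have found two values of $t$ at which $\det b^*$ has opposite
signs. Join them by a segment with parameter $\tau\in[0,1]$. The proofs of
(\ref{decouple}) and of Lemma~\ref{lm_flat} apply to these finite meshes, with
no need for weights. Choose $\omega$ and then $\theta$ small enough for all
three cases. The Galerkin matrix $\mathsf G(\tau)$ of $b$, on the functions that
vanish outside $\Pi_0$, then satisfies
\begin{equation}\label{sign}
 \det\mathsf G(0)>0>\det\mathsf G(1).
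\end{equation}
From now on the prism is fixed.

\medskip\noindent
{\bf Step 2: insertion into a uniform mesh.}
Let $\Delta_N^0$ be obtained from $\Delta_N$ by splitting each of the five
elements $0AB$ at the origin into three at its centroid $M$. For small $\eps>0$
put $A_\eps=\eps A$ and $B_\eps=\eps B$. Replace $0AM$ and $0BM$ by $A_\eps AM$,
$B_\eps BM$, and the \emph{needle} $A_\eps B_\eps M$. Fill the remaining
pentagon $\eps N^{-1}\Pi_0$ with a scaled copy of the local mesh of Step~1. This
defines $\Delta_N^{\eps,\tau}$. For fixed $\eps$ these meshes form a
quasi-uniform family, and so do the $\Delta_N^0$.

Let $V^0$ and $V^{\eps,\tau}$ be the spaces of case (S), (R), or (D) on these
meshes. Dilate by the factor $N$, so that the five original elements have unit
size. We write
\[
 V^{\eps,\tau}=JV^0\oplus V'\oplus V'',
\]
with the following three parts.

The space $V''$ consists of the functions that vanish outside the small
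pentagon. On it $b$ has the matrix $\mathsf G(\tau)$.

In cases (R) and (D), $J$ is the pull-back of forms under the simplicial map
that collapses the small pentagon to the origin. On a needle it yields a bounded
multiple of the differential of the barycentric coordinate of $M$, and this
differential is bounded uniformly in $\eps$. In case (S), $J$ keeps the element
values and is zero on the needles and the small pentagon. In all cases
$\|Ju-u\|\le C\eps^{1/2}\|u\|$.

The space $V'$ is spanned in case (S) by the characteristic functions of the
needles. In case (R) it is spanned by the basis functions of the short side and
one long side of each needle. In case (D) it comes from the hat functions at
four of the five corners of the small pentagon. In the last two cases, a form in
$V'$ with coefficient vector of unit length has norm $O(1)$ outside the needles.
On at least one needle its transverse component has size $\eps^{-1}$, which
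gives a norm of order $\eps^{-1/2}$. Thus in all cases a function in $V'$ of
unit norm is, up to $O(\eps^{1/2})$ in $L^2$, supported on the needles and
bounded by $C\eps^{-1/2}$.

\medskip\noindent
{\bf Step 3: decoupling.}
We claim that, in orthonormal bases of $V^0$, $V'$, and $V''$, the matrix of $b$
on $V^{\eps,\tau}$ is
\begin{equation}\label{blocks}
 b|_{V^0}\ \oplus\ \tfrac12I\ \oplus\ \mathsf G(\tau)\ +\ o(1)
 \qquad\text{as }\eps\to0,
\end{equation}
in operator norm, uniformly for large $N$ and $\tau\in\{0,1\}$. There are three
kinds of terms to estimate.

First, functions of unit norm in $V'$ or $V''$ have $L^1$ norm $O(\eps^{1/2})$
and so tend weakly to zero. The part of $u\in V^0$ in a fixed large ball lies in
a fixed finite-dimensional space. The remaining part interacts with them through
a kernel bounded by $C|x|^{-2}$, which is square integrable on the surface
outside that ball, uniformly in $N$. Hence all couplings with $V^0$ are $o(1)$.

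Second, dilate once more, by $1/\eps$. Then $V''$ is a fixed finite-dimensional
space on the infinite cone, where $b$ is bounded in $L^2$. The needle parts of
unit functions in $V'$ become uniformly $O(\eps^{1/2})$ and tend weakly to zero.
Hence the couplings between $V'$ and $V''$ are $o(1)$.

Third, consider two needles. If they lie on the same face, the kernel vanishes.
Otherwise fix $\delta>0$. The parts of unit functions within distance $\delta$
of the origin have norm $O(\delta^{1/2})$. The other parts have $L^1$ norm
$O(\eps^{1/2})$ and lie at a distance of at least $\delta/C$ from each other.
Letting $\eps\to0$ and then $\delta\to0$ completes the proof of (\ref{blocks}).

\medskip\noindent
{\bf Step 4: instability of the static form.}
If the $L^2$ inf-sup constants of $b$ on the meshes $\Delta_N^0$ tend to zero
along a subsequence, we take that subsequence as $\Delta^{(j)}$. Otherwise they
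are bounded below for large $N$. Then (\ref{sign}) and (\ref{blocks}) give a
fixed $\eps>0$ such that, for all large $N$, the determinants of $b$ on
$V^{\eps,0}$ and $V^{\eps,1}$ have opposite signs. By continuity the matrix is
singular for some $\tau=\tau_N$, and we take the meshes
$\Delta_N^{\eps,\tau_N}$.

Either way we obtain a quasi-uniform sequence $\Delta^{(j)}$ with $h\to0$, with
spaces $V_j$ of the case under consideration, and $u_j\in V_j$ such that
\begin{equation}\label{null}
 \|u_j\|=1,\qquad \sup_{v\in V_j,\ \|v\|=1}|b(u_j,v)|\to0 .
\end{equation}

\medskip\noindent
{\bf Step 5: passage to the form $c$.}
We first show that $u_j\to0$ weakly. Let $u$ be a weak limit point. By
(\ref{null}) and density, $(\frac12-K)u=0$ in case (S), so that $u=0$. In case
(R) we get $(\frac12-M_0)u=0$. The same holds in case (D), because $M_0$
preserves divergence-free fields. Proposition~\ref{prop_cont} now gives
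$(\frac12+K)\Psi_0\divg u=0$. So $\Psi_0\divg u$ is constant, and since
$\divg u$ has zero mean, coercivity yields $\divg u=0$. Then
$u=\bn\times\nabla_\G\phi$ with $(\frac12-K)\phi$ constant. Hence $\phi$ is
constant and $u=0$.

Since $M_\kappa-M_0$ is compact in $L^2$, (\ref{infsup}) follows from
(\ref{null}) for the double layer equation and the MFIE.

For the CFIE we use case (D), in which $\tn{u_j}=1$. Let $v_j$ be any RWG fields
on $\Delta^{(j)}$ with $\tn{v_j}=1$. By Proposition~\ref{prop_EFIE}(ii),
$v_j=z_j+v_j'$, where the $z_j\in V_j$ are bounded and the $v_j'$ are precompact
in $L^2$. As $\divg u_j=0$,
\[
 c(u_j,v_j)=b(u_j,z_j)+b(u_j,v_j')
 -\ip{(M_\kappa-M_0+i\eta\kappa\Psi_\kappa)u_j}{v_j}.
\]
The first term tends to zero by (\ref{null}). The other two tend to zero by
compactness and the weak convergence of $u_j$. This proves (\ref{infsup}). \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
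\end{document}
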